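\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{remark}{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}\ }

\begin{document}

\title{Blow-up without space-time resonances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a quadratic system of Schr\"odinger equations on the line which has no space-time resonances of any order, but which blows up in finite time for arbitrarily small Schwartz data. We prove that this happens only in dimension one: if $d\geq 2$, for all nondegenerate dispersion relations and smooth compactly supported symbols, the absence of quadratic space-time resonances gives global existence and scattering.
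\end{abstract}

\maketitle

\section{Introduction}

If a quadratic dispersive system has no space-time resonances, are its small localized solutions global? The method of Germain, Masmoudi and Shatah rests on the principle that space-time resonances are the only interactions which matter for large times. This principle is formulated for a general dispersion relation in \cite[Section 1.2]{GMS}, and is presented for all dimensions $d\geq1$ in \cite{G}. We show that the answer is positive for $d\geq 2$ and negative for $d=1$.

\subsection{Known results}

\subsubsection*{Dimensions two and three}
Global existence for quadratic Schr\"odinger equations in the plane was obtained by Delort \cite{Delort} and in \cite{GMS}, for nonlinearities which vanish at zero frequency and contain no $u\bar u$ interaction; see Liu \cite{Liu} for a recent almost global result. It is remarked in \cite{GMS} that the proof carries over to systems which have neither quadratic nor cubic space-time resonances. Klein--Gordon systems with several speeds were treated in dimension three by Germain \cite{GKG}, Ionescu and Pausader \cite{IP} and Deng \cite{Deng}. For dimension two we refer to Deng, Ionescu and Pausader \cite{DIP} and Zhu \cite{Zhu}. Pusateri and Shatah \cite{PS} extended the null condition for wave equations to a class of nonresonant bilinear forms. Each of these works concerns a specific family of dispersion relations.

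\subsubsection*{Dimension one}
Tartar \cite{Tartar} considered systems of transport equations in which only waves with different velocities are multiplied. He proved that data which are small in $L^1$ give global solutions; see Bianchini and Staffilani \cite{BS} for the statement and a proof, and Luli, Yang and Yu \cite{LYY} for wave equations. In the dispersive setting adopted below, Bernicot and Germain \cite{BG} studied the first nonlinear iterate, and found that it behaves like a free wave when there are no space-time resonances.

\subsubsection*{Blow-up for small data}
Small solutions of Schr\"odinger equations are known to blow up for the nonlinearity $|u|^p$ with $p\leq 1+\frac2d$ (Ikeda and Wakasugi \cite{IW}), and for a quadratic system on the line (Ozawa and Sunagawa \cite{OS}). In these examples the interacting waves can travel together. We know of no earlier example without space-time resonances.

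\subsection{Space-time resonances and the null condition}
Consider on $\RR\times\RR^d$ the system
\begin{equation}\label{gen}
\p_t u_j+i\Lambda_j(D)u_j=\sum_{k,l=1}^n T_{q_{jkl}}(u_k,u_l),\qquad 1\leq j\leq n,
\end{equation}
where $T_q$ is the pseudo-product
$$
\widehat{T_q(f,g)}(\xi)=(2\pi)^{-d}\int q(\xi,\eta)\widehat f(\eta)\widehat g(\xi-\eta)\,d\eta .
$$
We assume that
\begin{equation}\tag{H}
\Lambda_j\in C^\infty(\RR^d;\RR),\qquad \det\nabla^2\Lambda_j\neq0\ \text{everywhere},\qquad q_{jkl}\in C_c^\infty(\RR^{2d}).
\end{equation}
Complex conjugates are allowed in the nonlinearity, since $\bar u_j$ can be added to the unknowns with the dispersion relation $-\Lambda_j(-\xi)$. Under (H) the linear decay is the best possible and no derivative is lost. The profiles $f_j=e^{it\Lambda_j(D)}u_j$ solve an ordinary differential equation in $L^2$. Thus a solution either exists for all $t\geq0$, or it \emph{blows up}: its $L^2$ norm tends to infinity at a finite positive time.

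The phase of an interaction is
$$
\varphi_{jkl}(\xi,\eta)=\Lambda_j(\xi)-\Lambda_k(\eta)-\Lambda_l(\xi-\eta).
$$
A point of $\operatorname{supp}q_{jkl}$ is a \emph{time resonance} if $\varphi_{jkl}=0$ there. It is a \emph{space resonance} if $\nabla_\eta\varphi_{jkl}=0$, which means that the two incoming waves have the same group velocity. It is a \emph{space-time resonance} if it is both. We say that the \emph{null condition} holds if, for each interaction,
\begin{equation}\label{null}
q=a\,\varphi+b\cdot\nabla_\eta\varphi\qquad\text{for some } a,b\in C_c^\infty .
\end{equation}
This is a smooth version of the condition in \cite{PS}. It is satisfied if there are no space-time resonances: take $(a,b)=q\,(\varphi,\nabla_\eta\varphi)/(\varphi^2+|\nabla_\eta\varphi|^2)$.

\subsection{Main results}

\begin{theorem}\label{thm1}
Let $d=1$. There is a system of Schr\"odinger equations with constant drifts, of the form \eqref{gen} and satisfying {\rm(H)}, such that:
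\begin{itemize}
\item[(i)] $|\p_\eta\varphi_{jkl}|\geq\frac12$ on $\operatorname{supp}q_{jkl}$, for all $j,k,l$;
\item[(ii)] every neighborhood of $0$ in the Schwartz class contains data whose solution blows up.
\end{itemize}
\end{theorem}

The system is \eqref{sys} below. Property (i) excludes space resonances, hence space-time resonances, of every order. It also implies that every term in the expansion of the solution in powers of the data scatters. The obstruction to global existence is therefore invisible at any finite order. It disappears in higher dimensions.

\begin{theorem}\label{thm2}
Let $d\geq2$, and assume {\rm(H)} and the null condition \eqref{null}. There is $\eps>0$ such that, if $\|\jp{x}u(0)\|_2\leq\eps$, the solution of \eqref{gen} is global. It scatters: for some $f_\infty$,
$$
\big\|\jp{x}^{7/8}(f(t)-f_\infty)\big\|_2\longrightarrow0\qquad\text{as }t\to\infty .
$$
\end{theorem}

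Pseudo-products are not responsible for the blow-up in Theorem~\ref{thm1}. The same mechanism works for differential equations, where it shows that Tartar's theorem does not survive the addition of a mass term. Consider
\begin{equation}\label{loc}
\left\{
\begin{aligned}
&(\p_t\pm\p_x)A_\pm=i\mu A_\mp,\qquad (\p_t\pm2\p_x)m_\pm=0,\\
&(\p_t+3\p_x)W=NW+WN^*+z\,(m_-+\tr W)\operatorname{Id},\\
&(\p_t-3\p_x)z=(m_++z)\tr W .
\end{aligned}\right.
\end{equation}
Here $A_\pm$ are complex, $m_\pm$ and $z$ are real, and $W$ is a Hermitian $4\times4$ matrix. The only nonzero entries of the matrix $N$ are $N_{21}=N_{43}=A_+$ and $N_{32}=\bar A_+$. If $\mu=0$, Tartar's theorem applies. If $\mu=1$, the group velocities of $A_\pm$ lie in $(-1,1)$, so the factors of each product still have uniformly separated velocities.

\begin{theorem}\label{thm3}
If $\mu=1$, every neighborhood of $0$ in the Schwartz class contains data for which the solution of \eqref{loc} becomes unbounded in finite time.
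\end{theorem}

\begin{remark}
\begin{enumerate}
\item The two counterexamples are built for the purpose and have no coercive conservation law. The instability which drives them also occurs in a system conserving the $L^2$ norm; see Section~\ref{outline}. We do not estimate the blow-up time.
\item Theorem~\ref{thm2} makes no assumption on cubic resonances, or on the size of the quadratic resonant set. For instance, it applies to the Schr\"odinger equation in the plane with a frequency truncation of $\p_1|u|^2$, for which $\nabla_\eta\varphi=-2\xi$.
\item Theorem~\ref{thm2} does not contain the theorem of \cite{GMS}, whose symbol is not compactly supported and need not satisfy \eqref{null} at the origin.
\end{enumerate}
\end{remark}

\subsection{Plan of the proof}\

\noindent$\bullet$ Section~\ref{system} defines the system of Theorem~\ref{thm1}, and Section~\ref{outline} reduces the theorem to two propositions.

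\noindent$\bullet$ Section~\ref{linear} collects three lemmas of linear harmonic analysis.

\noindent$\bullet$ Section~\ref{reflection} shows that a small dispersing wave amplifies the waves which it reflects at late times.

\noindent$\bullet$ Sections~\ref{growth} and~\ref{blowup} prove the two propositions.

\noindent$\bullet$ Section~\ref{global} proves Theorem~\ref{thm2}, and Appendix~\ref{appendix} proves Theorem~\ref{thm3}.

\subsection{Notations}
We write $A\lesssim B$ for $A\leq CB$, and set $\jp{x}=(1+|x|^2)^{1/2}$, $D=-i\nabla$ and $\widehat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$. The spectrum of $f$ is the support of $\widehat f$. For $a\in\RR$, the space $Y_a$ has the norm
$$
\|f\|_{Y_a}=\|\jp{x}^{-a}f\|_2,
$$
so that large $a$ allows growth. Estimates involving an unspecified exponent $N$ hold for all $N$, with constants depending on $N$.

\section{The system and its resonances}\label{system}

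\subsection{Definition}
Let $\delta>0$ be a small absolute constant. Let $\chi$ be smooth and even, with $0\leq\chi\leq1$, equal to $1$ on $[-\delta,\delta]$ and supported in $[-2\delta,2\delta]$. Put
$$
P=\chi(D),\qquad Q(f,g)=P(Pf\cdot Pg),\qquad L_c=\p_t+c\,\p_x-i\p_x^2 .
$$
The dispersion relation of $L_c$ is $c\xi+\xi^2$, and we denote its group by $U_c(t)$. The unknowns are $A$, $B$, $w=(w_1,\dots,w_6)$, $v$, $p_0$, $p_1$, and the system is
\begin{subequations}\label{sys}
\begin{gather}
L_3A=0,\qquad L_{-3}B=0,\label{sysA}\\
\begin{aligned}
L_{-4}w_2&=Q(A,w_1),& L_{4}w_3&=Q(\bar A,w_2),& L_{-4}w_4&=Q(A,w_3),\\
L_{4}w_5&=Q(B,w_4),& L_{-4}w_6&=Q(\bar B,w_5),& L_{4}w_1&=Q(B,w_6),
\end{aligned}\label{sysw}\\
L_0v=Q(\re w_1,v),\label{sysv}\\
L_0p_0=L_1p_1=Q(p_0,\bar p_1)+Q(\re w_1,v).\label{sysp}
\end{gather}
\end{subequations}

\subsection{Absence of space resonances}
On $\operatorname{supp}\chi$, the group velocity of a solution of $L_cu=0$, or of its conjugate, is within $4\delta$ of $c$. In every product in \eqref{sys} the two drifts differ by at least $1$. This proves Theorem~\ref{thm1}(i).

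An interaction of higher order is a tree of quadratic ones. Some vertex of the tree has two leaves as inputs. The derivative of the total phase with respect to the frequency exchanged between these leaves is $\p_\eta\varphi$ for that vertex, so it does not vanish. Furthermore, by nonstationary phase in $\eta$, two profiles which stay bounded in the Schwartz class produce a source which is $O(t^{-N})$ in that class. By induction, each term of the expansion of the profile in powers of the data converges as $t\to\infty$.

\subsection{The equation for the profile of $w$}
Let $\eps>0$. We always take
$$
\widehat A(0,\xi)=\widehat B(0,\xi)=\eps\chi(2\xi).
$$
Then $PA=A$, $B(t,x)=A(t,-x)$, and \eqref{sysw} is a complex linear system for $w$. Until the end of Section~\ref{blowup}, constants may depend on $\eps$. Let
$$
K(t)=U_{-4}(-t)\,P\,A(t)\,P\,U_4(t).
$$
A tilde on an operator will denote its conjugate by the reflection $x\mapsto-x$. The profiles $f_j$ of the $w_j$ satisfy
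\begin{equation}\label{prof}
\begin{aligned}
\p_tf_2&=Kf_1,&\p_tf_3&=K^*f_2,&\p_tf_4&=Kf_3,\\
\p_tf_5&=\widetilde Kf_4,&\p_tf_6&=\widetilde K^*f_5,&\p_tf_1&=\widetilde Kf_6 .
\end{aligned}
\end{equation}
In Fourier space,
\begin{equation}\label{Kf}
\widehat{K(t)g}(\xi)=\int e^{it\varphi(\xi,\eta)}k(\xi,\eta)\widehat g(\eta)\,d\eta,
\end{equation}
where
$$
\varphi(\xi,\eta)=-7\xi-\eta+2\xi\eta-2\eta^2,\qquad k(\xi,\eta)=\frac{\eps}{2\pi}\chi(\xi)\chi(\eta)\chi(2\xi-2\eta).
$$
The time resonances form a curve $\eta=\gamma(\xi)$, with $\gamma(\xi)=-7\xi+O(\xi^2)$.

\section{Two propositions and outline of the proof}\label{outline}

By a Schwartz solution we mean a solution with Schwartz data. Theorem~\ref{thm1}(ii) follows at once from the next two statements.

\begin{proposition}\label{propgrowth}
For every $\eps>0$ and $b\geq0$, there is a Schwartz solution of \eqref{sysw} such that $\sup_{t\geq1}t^{-b}\|w(t)\|_2=\infty$.
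\end{proposition}

\begin{proposition}\label{propbound}
Suppose that all data in some neighborhood of $0$ in the Schwartz class give global solutions of \eqref{sys}. Then, if $\eps$ is small, every Schwartz solution of \eqref{sysw} satisfies $\|w(t)\|_2=O(t^{13})$ as $t\to\infty$.
\end{proposition}

Here is the picture behind Proposition~\ref{propgrowth}. The waves $A$ and $B$ are two receding mirrors, located near $x=3t$ and $x=-3t$. The faster wave $w$ bounces between them forever. Its reflection on $A$ is described by the operator
\begin{equation}\label{defS}
S=\iiint_{t_1<t_2<t_3}K(t_3)K(t_2)^*K(t_1)\,dt_1\,dt_2\,dt_3 .
\end{equation}
A wave crossing $A$ around time $t$ sees a chirp $\eps t^{-1/2}e^{ics^2/t}$, $|s|\lesssim t$. The primitive of this chirp is a Cornu spiral. Its diameter is $O(\eps)$, but each of its arms sweeps an area of order $\eps^2\log t$. As a result the reflection coefficient is of order $\eps^3\log t$, which eventually exceeds any constant.

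The logarithmic divergence of the third iterated integral of a chirp was found by Muscalu, Tao and Thiele \cite{MTT}, in connection with the spectral theory of Dirac operators. Amplification by a chirped pump is classical in plasma physics (Rosenbluth \cite{Ros}). Our use of these ideas is to let dispersion create the chirp from small localized data, and to repeat the reflection indefinitely.

Proposition~\ref{propbound} converts this growth into blow-up. If $w$ grows fast, then $v$ can grow faster than any exponential. On such short time scales $p_0$ and $p_1$ do not separate, so that $p_0\bar p_1$ acts as $|p_0|^2$. The test function method, used for $|u|^p$ in \cite{IW}, then applies.

\begin{remark}
\begin{enumerate}
\item For each $b$, the Schwartz data for which $\|w(t)\|_2=O(t^b)$ form a proper subspace which is a countable union of closed sets. By Baire's theorem, a generic solution of \eqref{sysw} obeys no polynomial bound.
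\item Keep \eqref{sysw}, discard $v,p_0,p_1$, and replace \eqref{sysA} by
\begin{align*}
L_3A&=-Q(\bar w_1,w_2)-Q(w_2,\bar w_3)-Q(\bar w_3,w_4),\\
L_{-3}B&=-Q(\bar w_4,w_5)-Q(w_5,\bar w_6)-Q(\bar w_6,w_1).
\end{align*}
This system conserves the $L^2$ norm and has no space resonances. Its linearization at the arbitrarily small solution $(A,B,0)$ contains \eqref{sysw}.
\end{enumerate}
\end{remark}

\section{Linear harmonic analysis}\label{linear}

\subsection{Localization of the interaction}
Define the intervals
$$
I_t=\{y:|y+t|\leq|t|/10\},\qquad O_t=\{x:|x-7t|\leq|t|/10\}.
$$

\begin{lemma}\label{lemloc}
For $t\in\RR$, one has $K(t)=\one_{O_t}K(t)\one_{I_t}+E(t)$ with $\|E(t)\|_{Y_N\to Y_{-N}}\lesssim\jp{t}^{-N}$. Moreover,
\begin{align}
\|K(t)\|_{Y_a\to Y_{a'}}+\|K(t)^*\|_{Y_a\to Y_{a'}}&\lesssim\jp{t}^{a-a'}&&(a,a'\in\RR),\label{Kab}\\
\|K(t)\widetilde K(s)\|_{L^2\to Y_{-4}}&\lesssim\jp{t}^{-N}s^{-N}&&(s\geq1,\ t\leq s).\label{causal}
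\end{align}
\end{lemma}

\begin{proof}
By \eqref{Kf}, the kernel of $K(t)$ is an oscillatory integral with phase $x\xi-y\eta+t\varphi$. The gradient of this phase is $(x-7t,-y-t)+O(\delta|t|)$. Outside $O_t\times I_t$ its size is $\gtrsim|x|+|y|+|t|$, so the kernel is $O((1+|x|+|y|+|t|)^{-N})$ there. This gives the bound on $E$.

Since $K(t)$ is uniformly bounded on $L^2$, and $\jp{x}$ is comparable to $\jp{t}$ on $I_t\cup O_t$, we get \eqref{Kab}. If $t\leq s$ and $s\geq1$, then $I_t$ and $-O_s$ are disjoint. Hence
$$
K(t)\widetilde K(s)=K(t)\widetilde E(s)+E(t)\big(\widetilde K(s)-\widetilde E(s)\big),
$$
and \eqref{causal} follows from the previous bounds.
\end{proof}

By \eqref{Kab}, the system \eqref{prof} can be solved in each $Y_a$, in both directions of time, with exponential bounds. The increments of $f$ have bounded spectrum, so the Schwartz class is preserved. Also by \eqref{Kab}, the integral \eqref{defS} converges absolutely, and
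\begin{equation}\label{Scrude}
S:Y_a\to Y_{a+6}\quad\text{is bounded for every }a.
\end{equation}

\subsection{A double singular integral}
Let $\ell(x)=\operatorname{sign}(x)\log\jp{x}$. Recall that $\int_0^\infty e^{\pm is\alpha}ds=\pm i(\alpha\pm i0)^{-1}$.

\begin{lemma}\label{lemlog}
If $m\in C_c^\infty((-1,1)^2)$, then, uniformly in $x\in\RR$,
$$
\iint\frac{e^{ix\alpha\beta}\,m(\alpha,\beta)}{(\alpha+i0)(\beta-i0)}\,d\alpha\,d\beta=2\pi i\,m(0,0)\,\ell(x)+O(\|m\|_{C^3}).
$$
\end{lemma}

\begin{proof}
Assume $\|m\|_{C^3}\leq1$, and let $\widehat m$ be the Fourier transform in $\beta$. Put
$$
h(\alpha,\lambda)=\int\frac{e^{i\lambda\beta}m(\alpha,\beta)}{\beta-i0}\,d\beta=i\int_{-\lambda}^\infty\widehat m(\alpha,s)\,ds .
$$
Then $h$, $\p_\alpha h$ and $\p_\lambda h$ are bounded, and $h(0,\lambda)=2\pi i\,m(0,0)\one_{\lambda>0}+O(\jp{\lambda}^{-1})$. The integral of the lemma equals
$$
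-i\pi h(0,0)+\int_0^1\frac{h(\alpha,x\alpha)-h(-\alpha,-x\alpha)}{\alpha}\,d\alpha
=\int_0^1\frac{h(0,x\alpha)-h(0,-x\alpha)}{\alpha}\,d\alpha+O(1).
$$
The region $|x|\alpha\leq1$ contributes $O(1)$. Elsewhere the last numerator is $2\pi i\,m(0,0)\operatorname{sign}x+O(|x\alpha|^{-1})$, and the result follows.
\end{proof}

\subsection{Changes of the frequency variable}

\begin{lemma}\label{lemcomp}
Let $\kappa$ be a smooth diffeomorphism defined near a compact interval. Let $s(x,\xi)$ vanish for $\xi$ outside this interval, and assume that $\p_\xi^js$ is bounded for every $j\geq0$. Then
$$
g\longmapsto\mathcal F^{-1}_\xi\int e^{-ix\kappa(\xi)}s(x,\xi)g(x)\,dx
$$
is bounded on every $Y_a$.
\end{lemma}

\begin{proof}
The Fourier transform maps $Y_a$ onto the Sobolev space $H^{-a}$. If $s$ does not depend on $x$, the lemma therefore expresses the invariance of Sobolev spaces under cut-offs and diffeomorphisms. In general, write $s(x,\xi)=\psi(\xi)\int e^{-iz\xi}s^\sharp(x,z)\,dz$, where $\psi$ is a cut-off and $|s^\sharp(x,z)|\lesssim\jp{z}^{-N}$. Multiplication by $s^\sharp(\cdot,z)$ has norm $O(\jp{z}^{-N})$ on $Y_a$, and translation by $z$ has norm $O(\jp{z}^{|a|})$. It remains to integrate in $z$.
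\end{proof}

\section{Estimates on $S$}\label{reflection}

Let $\mathcal I=[-2\delta/5,2\delta/5]$.

\begin{proposition}\label{propS}
Let $a\in\RR$ and $g\in Y_{a-1}$. Then $Sg$ belongs to $Y_a$, and its spectrum lies in $\mathcal I$. If the spectrum of $g$ also lies in $\mathcal I$, then
\begin{equation}\label{lower}
\|(\log\jp{x})\,g\|_{Y_a}\lesssim\|Sg\|_{Y_a}+\|g\|_{Y_a}.
\end{equation}
\end{proposition}

\begin{proof}
\step{Step 1: integration in time.}
Let $g$ be a Schwartz function. In $K(t_3)K(t_2)^*K(t_1)g$, call the successive frequencies $\eta,\xi',\eta',\xi$. The amplitude is $k(\xi,\eta')k(\xi',\eta')k(\xi',\eta)\widehat g(\eta)$. The phase is
$$
t_2\psi+(t_3-t_2)\alpha-(t_2-t_1)\beta,
$$
where
$$
\alpha=\varphi(\xi,\eta'),\qquad\beta=\varphi(\xi',\eta),\qquad\psi=\alpha+\beta-\varphi(\xi',\eta').
$$
The linear parts of $\alpha,\beta,\psi$ are $-7\xi-\eta'$, $-7\xi'-\eta$ and $-7\xi-\eta$. Thus $(\xi,\alpha,\beta,\psi)$ are coordinates on a fixed neighborhood of the origin, which contains the support of the amplitude because $\delta$ is small. For fixed $\xi$, the frequency integral is therefore a Schwartz function of $(t_1,t_2,t_3)$. Integrating in $t_2\in\RR$ restricts it to $\psi=0$. Integrating in $t_3-t_2>0$ and $t_2-t_1>0$ produces the factor $(\alpha+i0)^{-1}(\beta-i0)^{-1}$.

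On the support of the amplitude, $|\xi-\eta|\leq3\delta$. If moreover $\psi=0$, then $8\xi=\xi-\eta+O(\delta^2)$. Since $\frac38<\frac25$, the spectrum of $Sg$ lies in $\mathcal I$.

\step{Step 2: a formula for $S$.}
On $\psi=0$, the expression of $\varphi$ gives
\begin{align*}
\beta&=\varphi(\xi',\eta')-\varphi(\xi,\eta')=(\xi-\xi')(7-2\eta'),\\
\alpha&=\varphi(\xi',\eta')-\varphi(\xi',\eta)=(\eta-\eta')(1-2\xi'+2\eta+2\eta'),
\end{align*}
and
$$
2(\xi-\xi')(\eta-\eta')=\varphi(\xi,\eta)=(\gamma(\xi)-\eta)\big(1-2\xi+2\eta+2\gamma(\xi)\big).
$$
Hence $\eta=\gamma(\xi)-\nu\alpha\beta$, where $\nu(\xi,\alpha,\beta)$ is smooth near the origin, independent of $\delta$, and $\nu(0)=2/7$. For fixed $(\xi,\alpha)$, the map $\beta\mapsto\nu\beta$ is an increasing diffeomorphism on the relevant range. It changes $(\beta-i0)^{-1}d\beta$ only by a smooth positive factor. Taking $\nu\beta$ as the new variable, we obtain
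\begin{equation}\label{Sformula}
\widehat{Sg}(\xi)=\iint\frac{m(\xi,\alpha,\beta)\,\widehat g(\gamma(\xi)-\alpha\beta)}{(\alpha+i0)(\beta-i0)}\,d\alpha\,d\beta,
\end{equation}
with $m$ smooth and supported in a ball of radius $O(\delta)$ about the origin. If $\alpha=\beta=0$, then $\xi'=\xi$ and $\eta=\eta'=\gamma(\xi)$. So $m(\xi,0,0)$ is a smooth positive multiple of $k(\xi,\gamma(\xi))^3$.

\step{Step 3: the leading term.}
Insert the definition of $\widehat g$ in \eqref{Sformula}, and apply Lemma~\ref{lemlog} to $\p_\xi^jm(\xi,\cdot,\cdot)$ for each $j$. This yields
$$
\widehat{Sg}(\xi)=\int e^{-ix\gamma(\xi)}\big[2\pi i\,m(\xi,0,0)\,\ell(x)+s_0(x,\xi)\big]g(x)\,dx,
$$
with $\p_\xi^js_0$ bounded for every $j$. In other words,
$$
Sg=\mathcal C(\ell g)+S_0g,\qquad\widehat{\mathcal Ch}(\xi)=2\pi i\,m(\xi,0,0)\,\widehat h(\gamma(\xi)),
$$
where $\mathcal C$ and $S_0$ are bounded on $Y_a$ by Lemma~\ref{lemcomp}. By density and \eqref{Scrude}, this identity and the statement on the spectrum extend to $g\in Y_{a-1}$.

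Let $\phi$ be a cut-off equal to $1$ near $\mathcal I$ and supported in $|\eta|\leq0.42\,\delta$. If $\eta=\gamma(\xi)$ lies in its support, then
$$
|\xi-\eta|=\tfrac87|\eta|+O(\delta^2)<\delta/2,
$$
so that $m(\xi,0,0)\neq0$. By Lemma~\ref{lemcomp} with $\kappa=\gamma^{-1}$, there is an operator $\mathcal C'$, bounded on $Y_a$, such that $\mathcal C'\mathcal C=\phi(D)$. If the spectrum of $g$ lies in $\mathcal I$, then $g=\phi(D)g$, and
$$
\ell g=\mathcal C'(Sg-S_0g)+[\ell,\phi(D)]g .
$$
The commutator is bounded on $Y_a$, since $\ell$ is Lipschitz and $\phi(D)$ has a Schwartz kernel. This proves \eqref{lower}.
\end{proof}

\section{Estimates on $w$: proof of Proposition~\ref{propgrowth}}\label{growth}

Suppose that every Schwartz solution of \eqref{sysw} is $O(t^b)$ in $L^2$, and put $a=b+6$. Fix a nonzero Schwartz function $\phi_0$ with spectrum in $\mathcal I$. Let $t_0$ be large, and consider the solution of \eqref{prof} with
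$$
f_1(t_0)=g_0:=\phi_0(\cdot+4t_0),\qquad f_2(t_0)=\dots=f_6(t_0)=0 .
$$
At time $t_0$, this is a wave halfway between the two mirrors. By assumption,
$$
M=\sup_{t\geq t_0}t^{-a-3}\|f(t)\|_2
$$
is finite. By \eqref{Kab}, $f_1(t)$ and $f_4(t)$ converge in $Y_{a-1}$ as $t\to\infty$, to limits $g_1$ and $g_4$. Let
$$
G=\|g_1\|_{Y_a}+\|g_4\|_{Y_a}.
$$
In the rest of this section, \emph{implicit constants do not depend on $t_0$}. Note that $M\gtrsim t_0^{-a-3}$.

\subsection{Equations for the limits}
For $t\in\RR$, let
$$
e(t)=\one_{t\geq t_0}K(t)f_1(t)-K(t)g_1
=-\one_{t<t_0}K(t)g_0-\int_{\max(t,t_0)}^\infty K(t)\widetilde K(s)f_6(s)\,ds .
$$
If $t<t_0$, the distance from $I_t$ to $-4t_0$ is $\gtrsim t_0+|t|$. Lemma~\ref{lemloc} then gives $\|K(t)g_0\|_{Y_{-4}}\lesssim\jp{t}^{-N}t_0^{-N}$. The integral is controlled by \eqref{causal}. Therefore
\begin{equation}\label{err}
\|e(t)\|_{Y_{-4}}\lesssim\jp{t}^{-2}M/t_0 .
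\end{equation}
The first line of \eqref{prof} gives
$$
g_4=\iiint_{t_1<t_2<t_3}K(t_3)K(t_2)^*\big[K(t_1)g_1+e(t_1)\big]\,dt_1\,dt_2\,dt_3,
$$
and $\|K(t_3)K(t_2)^*\|_{Y_{-4}\to L^2}\lesssim\jp{t_3}^{-2}\jp{t_2}^{-2}$ by \eqref{Kab}. By reflection, \eqref{err} also holds for $\one_{t\geq t_0}\widetilde K(t)f_4(t)-\widetilde K(t)g_4$, and the second line of \eqref{prof} is treated in the same way. We obtain
\begin{equation}\label{loop}
g_4=Sg_1+r_4,\qquad g_1=g_0+\widetilde Sg_4+r_1,\qquad\|r_1\|_2+\|r_4\|_2\lesssim M/t_0 .
\end{equation}

\subsection{Control of $M$ by $G$}
By \eqref{Kab} and \eqref{err}, for $t\geq t_0$,
$$
\|\p_tf_2\|_2+\|\p_tf_5\|_2\lesssim t^a(G+M/t_0).
$$
Three integrations of \eqref{prof} yield
\begin{equation}\label{M1}
M\lesssim G+M/t_0+t_0^{-a-3}.
\end{equation}
For $s\geq t_0$, the intervals $\pm O_s$ do not meet $\{|x|\leq6t_0\}$. Only $E$ and $\widetilde E$ contribute to $g_4$ and $g_1-g_0$ in this region, so
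\begin{equation}\label{inner}
\|\one_{|x|\leq6t_0}(g_1-g_0)\|_2+\|\one_{|x|\leq6t_0}g_4\|_2\lesssim M/t_0 .
\end{equation}
In particular, $t_0^{-a}\lesssim\|\one_{|x|\leq6t_0}g_0\|_{Y_a}\lesssim G+M/t_0$. Together with \eqref{M1}, this shows that for $t_0$ large
\begin{equation}\label{MG}
0<M\lesssim G .
\end{equation}

\subsection{Conclusion}
By \eqref{loop} and Proposition~\ref{propS}, the function $h=g_1-r_1\in Y_{a-1}$ has spectrum in $\mathcal I$. We have $\|\one_{|x|\leq t_0}g_0\|_2\lesssim t_0^{-a-4}\lesssim M/t_0$. Thus \eqref{loop}, \eqref{inner} and \eqref{MG} give $\|\one_{|x|\leq t_0}h\|_2\lesssim G/t_0$. Using \eqref{lower},
$$
(\log t_0)\|g_1\|_{Y_a}\lesssim\|(\log\jp{x})\,h\|_{Y_a}+G\lesssim\|Sh\|_{Y_a}+G .
$$
But $Sh=g_4-r_4-Sr_1$, whose norm in $Y_a$ is $O(G)$ by \eqref{Scrude}, since $a\geq6$. The same argument applies to $h=g_4-r_4$, for which $\widetilde Sh=g_1-g_0-r_1-\widetilde Sr_4$; here we also use $\|g_0\|_{Y_a}\lesssim t_0^{-a}\lesssim G$. Adding the two estimates gives
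$$
(\log t_0)\,G\lesssim G .
$$
Since $0<G<\infty$, this is impossible for $t_0$ large. \qed

\section{Estimates on $v$, $p_0$ and $p_1$: proof of Proposition~\ref{propbound}}\label{blowup}

Set $\|g\|_{\mathcal S_n}=\sum_{j\leq n}\|\jp{x}^n\p_x^jg\|_2$. By hypothesis, there are $n\geq1$ and $\eps_0>0$ such that the solution of \eqref{sys} is global when each component of the data has $\mathcal S_n$ norm at most $\eps_0$. Take $\eps$ so small that $A(0)$ and $B(0)$ satisfy this condition. Let $w$ be a Schwartz solution of \eqref{sysw}. By linearity we may assume that $w(0)$ satisfies the condition too. Constants may now depend on $w$.

We shall use the four solutions $\omega w$, $\omega\in\{\pm1,\pm i\}$. Let $V=P\re(\omega w_1)$ for one of them. This potential is real, and equation \eqref{sysv} reads
\begin{equation}\label{eqv}
L_0v=PVPv .
\end{equation}
The exponential bounds for \eqref{prof} and Bernstein's inequality give
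\begin{equation}\label{Vdecay}
\|\jp{x}^NV(t)\|_\infty\lesssim e^{C_Nt}.
\end{equation}

\subsection{Control of $v$ for Schwartz data}
We claim that
\begin{equation}\label{vexp}
\|v(t)\|_2\lesssim e^{Ct}\|v(0)\|_{\mathcal S_n}.
\end{equation}
By linearity, assume $\|v(0)\|_{\mathcal S_n}=\eps_0$, and put $F=PVPv$. Fix $T\geq2$ and $y\in\RR$, and define
$$
\phi(t)=e^{-\rho t}(T-t)^2,\qquad\theta_0(x)=\jp{(x-y)/\lambda}^{-2},\qquad\theta=P^2\theta_0 ,
$$
where $\lambda$ and $\rho$ are large constants, independent of $T$ and $y$. The kernel of $P^2$ has integral $1$, and $|\theta_0(x-x')-\theta_0(x)|\lesssim\lambda^{-1}\jp{x'}^3\theta_0(x)$. We can thus fix $\lambda$ so that $\frac12\theta_0\leq\theta\leq2\theta_0$. Replacing $v$ by $-v$ if necessary, we may assume
\begin{equation}\label{sign}
\re\int_0^T\!\!\int\phi\,\theta_0\,PF\,dx\,dt\geq0 .
\end{equation}
Let $p_0,p_1$ solve \eqref{sysp} with zero data; they are global by hypothesis. The functions $z_j=Pp_j$ satisfy
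\begin{equation}\label{eqz}
L_0z_0=L_1z_1=P^2(z_0\bar z_1)+PF .
\end{equation}
Denote by $\|\cdot\|_\theta$ the norm of $L^2(\theta\,dx)$, and put
$$
Z^2=\|z_0\|_\theta^2+\|z_1\|_\theta^2,\qquad r=z_0-z_1 .
$$
The nonlinear terms cancel in the equation for $r$, which is $\p_tr=i\p_x^2r+\p_xz_1$. On functions with spectrum in $[-2\delta,2\delta]$, derivatives are convolutions with Schwartz functions, hence are bounded for $\|\cdot\|_\theta$. Thus $\|\p_tr\|_\theta\lesssim Z$. Since $r(0)=0$ and $-\phi'\geq\rho\phi$,
$$
\rho\int_0^T\phi\|r\|_\theta^2\,dt\leq\int_0^T\phi\,\p_t\|r\|_\theta^2\,dt\lesssim\int_0^T\phi Z^2\,dt,
$$
with a constant independent of $\rho$. Fix $\rho$ so that $\int_0^T\phi\|r\|_\theta^2\leq\frac12\int_0^T\phi Z^2$.

Now multiply \eqref{eqz} by $\phi\theta_0$ and integrate. By \eqref{sign} and the identity $2\re z_0\bar z_1=|z_0|^2+|z_1|^2-|r|^2$,
$$
\frac14\int_0^T\phi Z^2\leq\re\int_0^T\!\!\int\phi\,\theta_0\,L_0z_0\lesssim\int_0^T(|\phi'|+\phi)Z\lesssim T\Big(\int_0^T\phi Z^2\Big)^{1/2}.
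$$
Consequently $\int_0^{T-1}Z^2\,dt\lesssim e^{CT}$. On the other hand, \eqref{eqv} and \eqref{eqz} give
$$
Pv(t)=z_0(t)+U_0(t)Pv(0)-\int_0^tU_0(t-s)P^2(z_0\bar z_1)(s)\,ds .
$$
The kernel of $U_0(t)P^2$ is $O(\jp{t}^2\jp{x}^{-2})$. It follows that
$$
\|Pv\|_{L^2([0,T-1]\times[y,y+1])}\lesssim e^{CT}.
$$
This bound is uniform in $y$, and is not affected by the sign of $v$. Summing over $y\in\mathbb Z$ with the help of \eqref{Vdecay}, we get $\|F\|_{L^2([0,T-1]\times\RR)}\lesssim e^{CT}$. This proves \eqref{vexp}.

\subsection{Control of the propagator on $L^2$}
Let $\mathcal G_V(t,s)$ be the propagator of \eqref{eqv} on $L^2$. Since $PVP$ is self-adjoint, $\mathcal G_V(t,s)^{-1}=\mathcal G_{-V}(t,s)^*$. Setting
$$
\Gamma=\max_\pm\sup_{0\leq t\leq T}\|\mathcal G_{\pm V}(t,0)\|\in[1,\infty),
$$
we therefore have $\|\mathcal G_{\pm V}(t,s)\|\leq\Gamma^2$ for $s,t\in[0,T]$.

Given $R\geq1$ and $\|g\|_2=1$, write $g=g'+g''$ with $g'=\chi(D/2)(\one_{|x|\leq R}\,g)$. Then $\|g'\|_{\mathcal S_n}\lesssim R^n$, and \eqref{vexp} applies to $g'$, for $V$ and for $-V$. Furthermore $Pg''=P(\one_{|x|>R}\,g)$, so \eqref{Vdecay} gives
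$$
\|V(s)PU_0(s)g''\|_2\lesssim e^{Cs}R^{-4n}.
$$
Using the formula
$$
\mathcal G_V(t,0)g''=U_0(t)g''+\int_0^t\mathcal G_V(t,s)PV(s)PU_0(s)g''\,ds,
$$
we obtain $\Gamma\lesssim e^{CT}(R^n+\Gamma^2R^{-4n})$. The choice $R^n=\Gamma^{1/2}$ yields $\Gamma\lesssim e^{2CT}$. Hence
\begin{equation}\label{Gexp}
\log\|\mathcal G_{\pm V}(t+\tau,t)\|\leq C(1+t)\qquad(t\geq0,\ 0<\tau\leq1).
\end{equation}

\subsection{Control of $w$}
The profile $g$ of a nonzero solution of \eqref{eqv} satisfies $\p_tg=Hg$, where $H=U_0(-t)PVPU_0(t)$ is self-adjoint. By \eqref{sysw} and Bernstein's inequality, $\|H'(s)\|\lesssim\|w(s)\|_2\lesssim\|w(t)\|_2$ for $|s-t|\leq1$. The function $l=\log\|g\|_2$ satisfies
$$
l'=\frac{\langle Hg,g\rangle}{\|g\|_2^2},\qquad
l''=\frac{\langle H'g,g\rangle}{\|g\|_2^2}+2\Big(\frac{\|Hg\|_2^2}{\|g\|_2^2}-(l')^2\Big)\geq-\|H'\| .
$$
Apply Taylor's formula on $[t,t+\tau]$, and take the supremum over $g(t)$ and over the sign of $V$. With \eqref{Gexp}, this gives
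$$
\|PV(t)P\|_{L^2\to L^2}\lesssim\frac{1+t}{\tau}+\tau\|w(t)\|_2\qquad(0<\tau\leq1).
$$
Testing $PVP$ on the translates of $\mathcal F^{-1}[\chi(\cdot/2)]$ shows that $\|V*(\mathcal F^{-1}\chi)^2\|_\infty\lesssim\|PVP\|$. The function $\chi*\chi$ is positive on $[-2\delta,2\delta]$, which contains the spectrum of $V$. Therefore $\|V\|_\infty\lesssim\|PVP\|$. Taking $\omega=1$ and $\omega=i$, we conclude that
\begin{equation}\label{w1}
\|Pw_1(t)\|_\infty\lesssim\frac{1+t}{\tau}+\tau\|w(t)\|_2 .
\end{equation}

Let $T\geq1$ and $M(T)=\sup_{0\leq t\leq T}\|w(t)\|_2$. We have $\|Q(A,w_1)\|_2\leq\|A\|_2\|Pw_1\|_\infty$. Integrating the six equations \eqref{sysw} in turn, and using \eqref{w1}, we find
$$
M(T)\lesssim T^6\Big(1+\sup_{0\leq t\leq T}\|Pw_1(t)\|_\infty\Big)\lesssim\frac{T^7}{\tau}+T^6\tau M(T).
$$
Choosing $\tau=cT^{-6}$ with $c$ small gives $M(T)\lesssim T^{13}$. This proves Proposition~\ref{propbound}, and hence Theorem~\ref{thm1}. \qed

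\section{Global existence in dimension $d\geq2$}\label{global}

This section is independent of Sections~\ref{system} to~\ref{blowup}. We remove the term $a\varphi$ in \eqref{null} by a normal form \cite{Shatah}. The term $b\cdot\nabla_\eta\varphi$ is integrable in time when evaluated on free waves. As in Tartar's proof, this property passes to profiles of bounded variation.

\subsection{Multilinear estimates}
Let $\sigma=1-\frac1{4d}$, and
$$
\|f\|_X=\sum_{R\in\{1,2,4,\dots\}}R^\sigma\|f\|_{L^2(\mathcal A_R)},
$$
where $\mathcal A_1=\{|x|\leq1\}$ and $\mathcal A_R=\{R/2<|x|\leq R\}$ for $R\geq2$. Then $\|\jp{x}^{7/8}f\|_2\lesssim\|f\|_X\lesssim\|\jp{x}f\|_2$, and translation by $y$ has norm $O(\jp{y}^\sigma)$ on $X$.

Let $k\in\{2,3\}$, let $\Lambda^0,\dots,\Lambda^k$ be taken among the $\Lambda_j$, and let $m\in C_c^\infty(\RR^{kd})$. Define
$$
\mathcal M(t)=\int e^{ix\cdot\sum\xi_i}\,e^{it(\Lambda^0(\sum\xi_i)-\sum\Lambda^i(\xi_i))}\,m(\xi_1,\dots,\xi_k)\prod_{i=1}^k\widehat f_i(\xi_i)\,\frac{d\xi_i}{(2\pi)^d}.
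$$

\begin{proposition}\label{propmulti}
{\rm(i)} For $t\geq0$, $\|\mathcal M(t)\|_X\lesssim\jp{t}^{\sigma+1-k}\prod\|f_i\|_X$.

{\rm(ii)} If $k=2$ and $m=b\cdot(\nabla\Lambda^2(\xi_2)-\nabla\Lambda^1(\xi_1))$ with $b\in C_c^\infty$, then
$$
\int_0^\infty\|\mathcal M(t)\|_X\,dt\lesssim\|f_1\|_X\|f_2\|_X .
$$
\end{proposition}

We begin with two reductions. Let $\chi\in C_c^\infty(\RR^d)$ be equal to $1$ on a large ball. Write $m$, or $b$, as $\prod\chi(\xi_i)$ times its own Fourier integral. This amounts to translating the $f_i$, with rapidly decaying weights. It therefore suffices to treat $m=\prod\chi(\xi_i)$ in (i), and, after relabeling the coordinates, $b=\chi(\xi_1)\chi(\xi_2)e_1$ in (ii). Next, by definition of $X$, we may assume that $f_i$ is supported in $\mathcal A_{R_i}$ and that $\|f_i\|_2=1$. Put
$$
R=\max R_i,\qquad u_i=e^{-it\Lambda^i(D)}\chi(D)f_i .
$$

The kernel of $\mathcal M(t)$ is a function of $z=(x-y_1,\dots,x-y_k)$. By nonstationary phase,
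\begin{equation}\label{kernel}
\text{this kernel is $O(|z|^{-N})$ for $|z|\geq C\jp{t}$.}
\end{equation}
Thus $\mathcal M(t)$ is $O(|x|^{-N})$ for $|x|\geq C'(R+t)$, and
\begin{equation}\label{XL2}
\|\mathcal M(t)\|_X\lesssim(R+t)^\sigma\|\mathcal M(t)\|_2+(R+t)^{-2}.
\end{equation}
By (H) and stationary phase, $e^{-it\Lambda_j(D)}$ composed with any smooth compactly supported multiplier maps $L^1$ to $L^\infty$ with norm $O(\jp{t}^{-d/2})$. Together with Bernstein's inequality, this gives
\begin{equation}\label{disp}
\|u_i(t)\|_\infty\lesssim\min(1,R_i/\jp{t})^{d/2}\leq\min(1,R_i/\jp{t}).
\end{equation}

\begin{proof}[Proof of {\rm(i)}]
Interpolating \eqref{disp} with the $L^2$ bound,
$$
\|u_i\|_4\lesssim R_i^\sigma\jp{t}^{-1/2},\qquad\|u_i\|_6+\|u_i\|_\infty\lesssim R_i^\sigma\jp{t}^{-2/3}.
$$
We have $\|\mathcal M\|_2=\|\prod u_i\|_2$. Either put all factors in $L^{2k}$, or put one with $R_i=R$ in $L^2$ and the others in $L^\infty$. This gives
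$$
\|\mathcal M(t)\|_2\lesssim\min\big(\jp{t}^{1-k},\,R^{-\sigma}\jp{t}^{-2(k-1)/3}\big)\prod R_i^\sigma .
$$
We conclude by \eqref{XL2}, since $\sigma\geq\frac23$.
\end{proof}

\subsection{The null form}
In (ii) we may assume by symmetry that $r:=R_1\leq R_2=R$. Let
$$
J_i=x_1-t\,(\p_1\Lambda^i)(D)=e^{-it\Lambda^i(D)}\,x_1\,e^{it\Lambda^i(D)}.
$$
Then $\|\mathcal M(t)\|_2=\|F(t)\|_2$, where
\begin{equation}\label{defF}
F=u_1\,(\p_1\Lambda^2)(D)u_2-u_2\,(\p_1\Lambda^1)(D)u_1=\frac1t\,(u_2\,J_1u_1-u_1\,J_2u_2).
\end{equation}
We have
\begin{equation}\label{Jb}
\|F\|_2\lesssim1,\qquad\|J_1u_1\|_\infty\lesssim r\,(r/t)^{d/2},\qquad\|J_2u_2\|_2\lesssim R .
\end{equation}

\begin{lemma}\label{lemnull}
Let $1\leq r\leq R$. Let $f_1,f_2$ have unit $L^2$ norm and be supported in $\{|x|\leq r\}$ and $\{|x|\leq R\}$ respectively. If $1\leq T\leq Rr$, then
$$
\int_T^{2T}\|F(t)\|_2\,dt\lesssim\Big(\frac{Rr}{T}\Big)^{3/4}\Big(\frac rT\Big)^{\frac{d-2}2}.
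$$
\end{lemma}

\begin{proof}
In Steps 1 and 2 we assume $r^2\leq T\leq t\leq2T$.

\step{Step 1: a pointwise bound for $u_1$.}
Use a smooth partition of unity at scale $1/r$ to write $\chi\widehat f_1=\sum_\theta h_\theta$, where $\theta$ runs over a bounded part of $r^{-1}\mathbb Z^d$ and $h_\theta$ is supported in $|\xi-\theta|\lesssim1/r$. Set
$$
c_\theta^2=\sum_{|\alpha|\leq2d+1}r^{-2|\alpha|}\|\p^\alpha h_\theta\|_2^2,\qquad v_\theta=\nabla\Lambda^1(\theta).
$$
By the support condition on $f_1$, $\sum c_\theta^2\lesssim1$. Multiplying $e^{-it\Lambda^1(D)}\mathcal F^{-1}h_\theta$ by $r(x/t-v_\theta)$ amounts to applying to $h_\theta$ the operator
$$
\frac{r^2}{t}\,\frac ir\nabla_\xi+r\big(\nabla\Lambda^1(\xi)-v_\theta\big).
$$
In the variable $r(\xi-\theta)$, its coefficients are uniformly smooth on the support of $h_\theta$. Recall also that $\|\mathcal F^{-1}h\|_1\lesssim r^{d/2}\sum_{|\alpha|\leq d}r^{-|\alpha|}\|\p^\alpha h\|_2$. The dispersive estimate thus gives
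$$
|u_1(t,x)|\lesssim(r/t)^{d/2}\sum_\theta c_\theta\,\jp{r(x/t-v_\theta)}^{-d-1}.
$$
Since $\nabla\Lambda^1$ is a local diffeomorphism, $\sum_\theta\jp{r(x/t-v_\theta)}^{-2d}\lesssim1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{pointwise}
|u_1(t,x)|^2\lesssim(r/t)^d\rho(x_1/t),\qquad\rho(s)=\sum_\theta c_\theta^2\,\jp{r(s-v_{\theta,1})}^{-2}.
\end{equation}

\step{Step 2: a propagation estimate for $u_2$.}
We use a positive commutator argument of the kind familiar in scattering theory \cite{Graf}. Let $\beta(t,x)=\int_{-\infty}^{x_1/t}\rho$. Then $0\leq\beta\lesssim1/r$ and $|\nabla_x^2\beta|\lesssim r/t^2$. We may modify $\Lambda^2$ away from $\operatorname{supp}\chi$ so that $\Lambda^2(D)$ has a Schwartz kernel. Taylor's formula for $\beta$ then gives
$$
\p_t\beta+i[\Lambda^2(D),\beta]=-t^{-2}\rho(x_1/t)J_2+O_{L^2\to L^2}(r/t^2).
$$
Both $u_2$ and $J_2u_2$ solve the free equation. Therefore
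$$
\frac{d}{dt}\langle\beta u_2,J_2u_2\rangle=-\frac1{t^2}\int\rho(x_1/t)|J_2u_2|^2\,dx+O(Rr/t^2).
$$
The bracket is $O(R/r)$, and $Rr/T\leq R/r$. Integrating over $[T,2T]$ and using \eqref{pointwise}, we get
$$
\int_T^{2T}\|u_1J_2u_2\|_2^2\,dt\lesssim(r/T)^d\,T^2\,\frac Rr=Rr\,(r/T)^{d-2}.
$$
By \eqref{Jb}, the other term in \eqref{defF} contributes $O\big(\frac{r^2}T(\frac rT)^{(d-2)/2}\big)$ to $\int_T^{2T}\|F\|_2$. Since $r^2/T\leq(Rr/T)^{1/2}$, we obtain, for $r^2\leq T$ and any $R\geq r$,
\begin{equation}\label{half}
\int_T^{2T}\|F\|_2\,dt\lesssim(Rr/T)^{1/2}(r/T)^{\frac{d-2}2}.
\end{equation}
This proves the lemma in that case.

\step{Step 3: the case $r^2>T$.}
Split $f_1$ into $O((r/\sqrt T)^d)$ pieces with disjoint supports, each contained in a ball of radius $\sqrt T$. After translating both functions, \eqref{half} applies to each piece, with $(\sqrt T,3R)$ in place of $(r,R)$. By the Cauchy--Schwarz inequality,
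$$
\int_T^{2T}\|F\|_2\,dt\lesssim\Big(\frac r{\sqrt T}\Big)^{\frac d2}\Big(\frac R{\sqrt T}\Big)^{\frac12}T^{-\frac{d-2}4}=\frac{R^{1/2}r}{T^{3/4}}\Big(\frac rT\Big)^{\frac{d-2}2}.
$$
This suffices, because $r\leq R$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propmulti}\,{\rm(ii)}]
By \eqref{XL2}, we have to show that
$$
\int_0^\infty(R+t)^\sigma\|F(t)\|_2\,dt\lesssim(Rr)^\sigma .
$$
The contribution of $t\leq1$ is $O(R^\sigma)$. For $t\geq Rr$, \eqref{disp}, \eqref{defF} and \eqref{Jb} give $\|F\|_2\lesssim Rr/t^2$, which is enough since $\sigma<1$. There remain the intervals $[T,2T]$ with $T$ dyadic and $1\leq T\leq Rr$. Let $c$ be a small constant.

\smallskip\noindent\emph{a)} The intervals with $T\geq cR$ contribute, by Lemma~\ref{lemnull}, at most a multiple of $\sum_{T\leq Rr}T^\sigma(Rr/T)^{3/4}\lesssim(Rr)^\sigma$, since $\sigma>\frac34$.

\smallskip\noindent\emph{b)} If $T<cR$ and $r\leq cR$, the supports of $f_1$ and $f_2$ are at distance at least $R/4$. Then $\|F\|_2\lesssim R^{-N}$ by \eqref{kernel}.

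\smallskip\noindent\emph{c)} If $T<cR$ and $r>cR$, write $T=R/\lambda$. Lemma~\ref{lemnull} and the bound $\|F\|_2\lesssim1$ give a contribution
$$
\lesssim R^\sigma\sum_{\lambda\geq1\text{ dyadic}}\min\big(R/\lambda,\,R^{3/4}\lambda^{d-1}\big)\lesssim R^\sigma R^{1-\frac1{4d}}\lesssim(Rr)^\sigma .
$$
This covers all cases.
\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}
Denote by $\mathcal B_m(t)$ the vector-valued pseudo-product with symbols $e^{it\varphi_{jkl}}m_{jkl}$, so that $\p_tf=\mathcal B_q(f,f)$. By Proposition~\ref{propmulti}(i), this equation can be solved in $X$ for as long as $\|f\|_X$ stays bounded. With $a,b$ as in \eqref{null}, put
$$
g=\mathcal B_{-ia}(f,f),\qquad h=f-g,\qquad\mathcal N=\mathcal B_{b\cdot\nabla_\eta\varphi}.
$$
Then
$$
\p_th=\mathcal N(h,h)+\mathcal N(h,g)+\mathcal N(g,f)-\mathcal B_{-ia}(\p_tf,f)-\mathcal B_{-ia}(f,\p_tf).
$$
Let
$$
Z(T)=\sup_{0\leq t\leq T}\|f(t)\|_X+\|h(0)\|_X+\int_0^T\|\p_th\|_X\,dt .
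$$
Substituting the expressions of $g$ and $\p_tf$, the last four terms in $\p_th$ become trilinear expressions of type $\mathcal M$ in $f$ and $h$. By Proposition~\ref{propmulti}(i), their norm in $X$ is $O(\jp{t}^{\sigma-2}Z^3)$, which is integrable. In the first term, write $h(t)=h(0)+\int_0^t\p_sh\,ds$ in both arguments. Minkowski's inequality and Proposition~\ref{propmulti}(ii) give
$$
\int_0^T\|\mathcal N(t)(h(t),h(t))\|_X\,dt\lesssim Z(T)^2 .
$$
Finally, $\|g(t)\|_X\lesssim\jp{t}^{\sigma-1}Z^2$. Altogether $Z\lesssim\eps+Z^2+Z^3$, while $Z(0)\lesssim\eps$. By continuity, if $\eps$ is small, the solution is global and $Z\lesssim\eps$ for all times. Hence $h(t)$ converges in $X$, and $g(t)\to0$ in $X$. \qed

\appendix
\section{Proof of Theorem~\ref{thm3}}\label{appendix}

The function $\omega=3\zeta-\jp{\zeta}$ is increasing and strictly concave, and vanishes at $\zeta=8^{-1/2}$. Let $\zeta(\omega)$ be its inverse, so that $\zeta''>0$. Take
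$$
A_+(t,x)=\eps\int e^{i(x\zeta(\omega)-t\jp{\zeta(\omega)})}\chi(\omega)\,d\omega,\qquad A_-=-i(\p_t+\p_x)A_+,
$$
with $\chi$ as in Section~\ref{system}. These functions solve the first equations in \eqref{loc}. Take $m_\pm=\eps\psi(x\mp2t)$, where $\psi\in C_c^\infty$ is nonnegative and equal to $1$ on $[-1,1]$. Thus $m_\pm=\eps$ on the strips $\Sigma_\pm=\{|x\mp2t|\leq1\}$. Finally, let $W(0)=0$ and $z(0)=\eps e^{-x^2}$. We show that the solution blows up for every $\eps>0$. Assume on the contrary that it is bounded on bounded time intervals. Constants may depend on $\eps$.

\step{Step 1: positivity.}
Along a line $x=y+3t$, let $\mathcal G(t,s)$ be the propagator of $\p_t\mathcal G=N\mathcal G$. Then
\begin{equation}\label{Wduh}
W(t)=\int_0^t\mathcal G(t,s)\mathcal G(t,s)^*\,\big[z\,(m_-+\tr W)\big](s)\,ds .
\end{equation}
The Picard iteration along characteristics preserves the conditions $W\geq0$ and $z\geq0$, so they hold for the solution. In particular, $z$ is positive and is nondecreasing along the lines $x+3t=\text{constant}$.

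\step{Step 2: amplification.}
On the line $x=y+3t$ we have $A_+=\eps\int e^{it\omega}e^{iy\zeta(\omega)}\chi(\omega)\,d\omega$. As in Section~\ref{reflection},
$$
\iiint_{t_1<t_2<t_3}A_+(t_3)\bar A_+(t_2)A_+(t_1)
=2\pi\eps^3\iint\frac{e^{iy\Psi}\,\chi(\alpha)\chi(\alpha+\beta)\chi(\beta)}{(\alpha+i0)(\beta-i0)}\,d\alpha\,d\beta,
$$
where $\Psi=\zeta(\alpha)+\zeta(\beta)-\zeta(\alpha+\beta)=\zeta(0)-\nu\alpha\beta$, with $\nu$ smooth and positive. Take $\nu\beta$ as a new variable and apply Lemma~\ref{lemlog}. The triple integral has modulus $\gtrsim\log|y|$ for $|y|$ large.

Suppose that the line is in $\Sigma_-$ at a large time $s$ and in $\Sigma_+$ at time $t$, so that $y=-5s+O(1)$. The entry $\mathcal G_{41}(t,s)$ is the same triple integral, restricted to $s<t_1<t_2<t_3<t$. At times $t'\notin[s,t]$ the line lies in $|x|\geq\frac32|t'|$, where nonstationary phase gives $|A_+|\lesssim(|t'|+|y|)^{-10}$. The restriction thus changes the integral by $O(1)$, and
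\begin{equation}\label{G41}
\tr\big(\mathcal G(t,s)\mathcal G(t,s)^*\big)\geq|\mathcal G_{41}(t,s)|^2\gtrsim\log^2s .
\end{equation}

\step{Step 3: one round trip.}
Let $\tau$ be large, and assume that
\begin{equation}\label{hyp}
z\geq\kappa>0\quad\text{on the segment }\ x=-2t+1,\ \ \tau\leq t\leq\tau+10 .
\end{equation}
Then $z\geq\kappa$ in $\Sigma_-$ for $\tau+2\leq t\leq\tau+10$. A line of speed $3$ which is in $\Sigma_+$ at time $t$ has crossed $\Sigma_-$ during an interval of length $\frac25$ contained in $[\frac{t-2}5,\frac{t+2}5]$. By \eqref{Wduh} and \eqref{G41},
$$
\tr W\gtrsim\kappa\log^2\tau\quad\text{in $\Sigma_+$, for }5\tau+12\leq t\leq5\tau+48 .
$$
Integrating the equation for $z$ across the right half of $\Sigma_+$, we get
\begin{equation}\label{both}
\min(z,\tr W)\geq c\kappa\log^2\tau\quad\text{for }-1\leq x-2t\leq0,\ \ 5\tau+13\leq t\leq5\tau+48,
\end{equation}
with $c>0$ independent of $\tau$ and $\kappa$. The line of speed $-3$ through $(t,2t-1)$ meets the right edge of $\Sigma_-$ at time $5t-2$. Hence \eqref{hyp} holds again, with $(\tau,\kappa)$ replaced by $(25\tau+63,\,c\kappa\log^2\tau)$.

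\step{Step 4: blow-up.}
Choose $\tau$ so large that $c\log^2\tau\geq2$. Since $z>0$, \eqref{hyp} holds for some $\kappa>0$. Iterating Step 3 and using \eqref{both}, we find, for any $M$, a time $t_1$ and an interval of length $1$ on which $z(t_1)\geq M$ and $\tr W(t_1)\geq M$.

For $t_1\leq t\leq t_1+\frac16$, let $Z(t)$ be the minimum of $\min(z,\tr W)$ over the section at time $t$ of the domain of determinacy of this interval. Since $W\geq0$ and $A_+$ is bounded, $|\tr(NW+WN^*)|\lesssim\tr W$. Integration along characteristics gives
$$
Z(t)\geq c'\Big(M+\int_{t_1}^tZ(s)^2\,ds\Big),
$$
with $c'>0$ independent of $M$ and $t_1$. For $M$ large, no bounded function satisfies this inequality on an interval of length $\frac16$. This is the desired contradiction. \qed

\end{document}
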